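# Slow decay of the Ricci curvature along immortal Ricci flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions 2 and 3, the curvature of an immortal Ricci flow on a closed manifold is $O(1/t)$. We show that in every dimension $n\geq 4$ this fails already for the Ricci curvature, even when the scalar curvature is $O(1/t)$. For each $\varepsilon>0$, we obtain an open set of metrics on a closed 4-manifold whose flows are immortal, have bounded curvature and scalar curvature $O(1/t)$, and have Ricci eigenvalues of both signs of size at least $t^{-1/2-\varepsilon}$. Under these bounds the exponent $1/2$ is optimal.

The flows collapse to hyperbolic 3-manifolds. Their Ricci curvature concentrates on two Taub–NUT bubbles, where a gradient in the length of the collapsing circles obstructs the Ricci-flat equation.

## 1. Introduction

This article is about the size of the Ricci tensor along *immortal* Ricci flows, that is, solutions of $\partial_tg=-2\operatorname{Ric}(g)$ on a closed manifold which exist for all $t\geq0$. Their long-time geometry is read from the metrics $t^{-1}g(t)$, so the natural curvature bound is the *Type III* bound $O(1/t)$. It holds for the whole curvature tensor in dimension 2 by Hamilton [Ha] and in dimension 3 by Bamler [Ba, Corollary 1.2]. In dimension 4 it fails for a Ricci-flat K3 surface, and more generally when a Ricci-flat space bubbles off.

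The Ricci tensor does not see a Ricci-flat bubble at leading order, so one may hope that it keeps the Type III bound. We prove that it does not.

### 1.1. Main motivations

**Question 1.1.** Does every immortal Ricci flow on a closed manifold satisfy $|\operatorname{Ric}|\leq C/t$? Is this true at least when $|\operatorname{Scal}|\leq C/t$?

Such a bound makes $g(t)$ and $g(2t)$ uniformly bi-Lipschitz, and brings the blow-downs within reach of the compactness theory for bounded Ricci curvature. Ricci bounds are assumed in long-time convergence results such as [FZZ].

There is a good deal of positive evidence. Immortal flows are of Type III if they are homogeneous [Bö], or invariant on nilpotent bundles over a circle [Wo]. For Kähler–Ricci flows with semiample canonical bundle, Song and Tian [ST] proved $|\operatorname{Scal}|\leq C/t$. They conjectured the Ricci bound away from the singular fibers, which Hein, Lee and Tosatti proved [HLT]. Near the singular fibers it is an open problem, see [Kon]. The flows of Deruelle and Ozuch [DO], which bubble off ALE spaces, are not of Type III but satisfy $|\operatorname{Ric}|\leq C/t$. To our knowledge, no counterexample to Question 1.1 was known in any dimension.

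### 1.2. Main results: failure of the Type III Ricci bound

We write $f\asymp f'$ if $C^{-1}f'\leq f\leq Cf'$ for all large $t$.

**Theorem 1.2.** *Let $(B^3,g_H)$ be a closed, connected, oriented hyperbolic manifold whose first positive Laplace eigenvalue satisfies $\lambda_1<1/5$, and set $\mu:=\lambda_1/4$. There are a closed 4-manifold $M$ and a nonempty $C^{10}$-open set of smooth metrics on $M$ whose Ricci flows are immortal and have the following properties.*

1. *$\sup_M|\operatorname{Rm}|\asymp1$ and $\sup_M|\operatorname{Scal}|\leq C/t$.*
2. *$\sup_M|\operatorname{Ric}|\asymp t^{-\frac12-\mu}$, and the Ricci tensor has eigenvalues of both signs of this size.*
3. *$\operatorname{Vol}(g(t))\asymp t^{3/2}$, and $(M,g(t)/4t)$ converges to $(B,g_H)$ in the Gromov–Hausdorff sense.*

There are closed oriented hyperbolic 3-manifolds with $b_1>0$ [Mi]. Take a map $\vartheta$ from one of them to $\mathbb R/2\pi\mathbb Z$ which is onto on $\pi_1$. On the associated $m$-fold cyclic cover, the test function $e^{i\vartheta/m}$ gives $\lambda_1=O(m^{-2})$. Thus $\mu$ can be arbitrarily small. Taking products with flat tori, we obtain the answer in all dimensions.

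**Corollary 1.3.** *Both parts of Question 1.1 have a positive answer in dimension $n$ if and only if $n\leq3$.*

In dimension 4, rescaling to unit volume multiplies curvatures by $\operatorname{Vol}^{1/2}\asymp t^{3/4}$, and the new time is comparable to $t^{1/4}$. This gives a second consequence.

**Corollary 1.4.** *There are immortal volume-normalized Ricci flows on closed 4-manifolds whose scalar curvature tends uniformly to $0$, while their Ricci curvature is bounded neither above nor below.*

By contrast, on a finite time interval in dimension 4, bounded scalar curvature implies bounded curvature according to [OA].

**Remark 1.5.** The exponent $1/2$ is optimal given (1), as expected from Wang's estimate $|\operatorname{Ric}|^2\lesssim|\operatorname{Rm}||\operatorname{Scal}|$ [Wa]. Indeed, bounded curvature gives $(\partial_t-\Delta)|\operatorname{Ric}|^2\leq C_0|\operatorname{Ric}|^2$. Hence $G:=|\operatorname{Ric}|^2-\frac{C_0+1}2\operatorname{Scal}$ satisfies $(\partial_t-\Delta)G\leq-G+C/t$. The maximum principle yields $G\leq C/t$, and so $|\operatorname{Ric}|\leq Ct^{-1/2}$.

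### 1.3. Related results

We use two techniques from the parabolic gluing constructions of Brendle–Kapouleas [BK] and Deruelle–Ozuch [DO]. The first is to compensate an obstruction lying in the kernel of the Lichnerowicz Laplacian by moving the gluing parameters. The second is to derive weighted estimates from Liouville theorems on the bubble, the neck and the background. Their bubbles are ALE, and the parameters are scales and rotations. Our bubbles have cubic volume growth, and the parameters are their positions. The kernel now decays only like $r^{-2}$, which calls for a different treatment of its coefficients.

Elliptic gluing of ALF spaces into collapsing circle bundles was carried out by Foscolo [Fo]. Ricci flow on noncompact ALF spaces is studied in [DG, KO]. The reduced flow on the base is that of [Li, Lo], and its stability is studied in [Kn]. We prove the facts about it that we need.

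### 1.4. Further directions

Our examples do not settle the Kähler problem mentioned above, and they leave the following open.

**Question 1.6.** Does $|\operatorname{Scal}|\leq C/t$ hold along every immortal Ricci flow on a closed manifold? Does the Ricci bound hold in dimension 4 if $t^{-1}g(t)$ is noncollapsed?

### 1.5. Discussion of the proofs

Away from two points, $M$ is a circle bundle over $B$ with a metric close to $4tg_H+e^{2u}d\theta^2$. The function $u$ solves a heat equation, so its gradient $a$ has size $t^{-1/2-\mu}$. A Taub–NUT metric placed in this background must be multiplied by the conformal factor $e^{2a\cdot x}$. This creates a Ricci tensor of size $|a|$ which lies in the kernel of the Lichnerowicz Laplacian. It cannot be removed by a small correction, and the flow responds by translating the bubble.

To pass to an exact flow, we treat the velocities of the bubbles and a finite-dimensional forcing of the background as *controls*. They are given by explicit feedback laws which damp the kernel and the slow modes of the error. Damping finitely many modes by feedback is a familiar device for dissipative equations, see [AT].

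### 1.6. Organization of the article

Section 2 computes the obstruction and Section 3 builds the approximate flows. Sections 4 to 6 contain the linear analysis. Section 7 proves immortality, and Section 8 proves the curvature estimates.

## 2. An obstruction on the Taub–NUT metric

### 2.1. Notations

We write $\Delta=\operatorname{tr}\nabla^2$, $\Delta_H=dd^*+d^*d$, and $\Delta_Lh=\Delta h+2\operatorname{Rm}*h-\operatorname{Ric}\circ h-h\circ\operatorname{Ric}$. The DeTurck vector field is $W(g,\tilde g)^l=g^{ij}(\Gamma(g)-\Gamma(\tilde g))^l_{ij}$. The failure of a family of metrics to be a Ricci flow modulo a vector field $X$ is
$$\mathcal E(g,X):=\partial_tg+2\operatorname{Ric}(g)-\mathcal L_Xg.$$
We fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we set $\sigma:=1/50$. The flows start at a large time $T$. Until Section 8, constants are independent of $T$, of the length of the time interval and of the controls.

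### 2.2. The metric and its kernel

Let $x:N=\mathbb R^4\to\mathbb R^3$ be the quadratic Hopf map, and let $K$ generate the Hopf action, of period $2\pi$. The function $r=|x|$ is smooth on $N$. Put $V=1+\frac1{2r}$ and $\rho=1+2r$. The Hopf connection $\eta$ satisfies $d\eta=*dV$, where $*$ is the Hodge star of $\mathbb R^3$. The Taub–NUT metric, in Gibbons–Hawking form [GH], is
$$g_N=V|dx|^2+V^{-1}\eta^2.$$
It is smooth, complete and hyperkähler, with parallel selfdual forms $\omega_i=dx_i\wedge\eta+V*dx_i$. The form
$$\Omega:=dK^\flat=dV^{-1}\wedge\eta-V*dV^{-1}$$
is closed and anti-selfdual. On functions of $x$, the Laplacian is $V^{-1}\Delta_{\mathbb R^3}$. Thus the $x_i$ are harmonic, and
$$\Delta\rho^s=8s\rho^{s-3}\big(1+(s+1)r\big).\tag{2.1}$$

Every symmetric 2-tensor is uniquely of the form
$$fg_N+\sum_i\phi_i\circ\omega_i,\qquad\phi_i\text{ anti-selfdual}.\tag{2.2}$$
Since the $\omega_i$ are parallel, $\Delta_L$ acts as $\Delta$ on $f$ and as $-\Delta_H$ on each $\phi_i$.

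**Lemma 2.1.** *The tensors $\mathbf o_i:=\nabla^2x_i$ equal $\pm\frac12\Omega\circ\omega_i$. They are traceless, divergence-free and annihilated by $\Delta_L$, and $|\nabla^l\mathbf o_i|\leq C_l\rho^{-2-l}$. For $a,v\in\mathbb R^3$, the tensor $a\cdot\mathbf o$ has the double eigenvalues $\pm|a|\rho^{-2}$, and*
$$d_{g_N}\!\operatorname{Ric}\big(2(a\cdot x)g_N\big)=-2a\cdot\mathbf o,\qquad\mathcal L_{v\cdot\nabla x}\,g_N=2v\cdot\mathbf o.\tag{2.3}$$

*Proof.* Differentiate $dx_i=-\iota_K\omega_i$ and use $\nabla K^\flat=\frac12\Omega$. This gives the formula for $\mathbf o_i$. Its properties follow because $\Omega$ is closed and coclosed and $|dV^{-1}|_{\mathbb R^3}=2\rho^{-2}$. In dimension 4 one has $d_g\!\operatorname{Ric}(2fg)=-2\nabla^2f-(\Delta f)g$, which gives (2.3). ∎

The next lemma is a variant, with a weaker decay assumption, of the description of the $L^2$ harmonic forms on $N$ [Hi].

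**Lemma 2.2.** *A closed anti-selfdual form $\phi$ on $N$ which tends to $0$ at infinity is a multiple of $\Omega$.*

*Proof.* Denote the circle action by $R_\theta$. Suppose first that $\phi$ has zero average. Then $\phi=d\xi$ with $\xi=\frac1{2\pi}\int_0^{2\pi}\theta\,\iota_KR_\theta^*\phi\,d\theta$. Let $\zeta=e^{-\varepsilon r}$. Since $|K|\leq1$ and $|dr|\leq1$, Stokes' theorem gives
$$\|\zeta\phi\|^2_{L^2}=-\int\zeta^2d\xi\wedge\phi\leq C\varepsilon\|\zeta\xi\|_{L^2}\|\zeta\phi\|_{L^2}\leq C\varepsilon\|\zeta\phi\|_{L^2}^2,$$
so $\phi=0$.

We may therefore assume that $\phi$ is invariant. Then $\iota_K\phi=-df$ for a smooth invariant function $f$ vanishing at the origin. We have $f=O(r)$ near the origin, $f=o(r)$ at infinity, and $\phi=df\wedge\eta-V*df$. The equation $d\phi=0$ reads $\Delta_{\mathbb R^3}(Vf)=0$. As $Vf$ is bounded near $0$ and grows sublinearly, it is constant. ∎

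## 3. First approximations

### 3.1. The manifold

Fix an eigenfunction $\varphi$ on $B$ with $\Delta\varphi=-4\mu\varphi$, and two points $q_1\neq q_2$ at which $d\varphi\neq0$. Choose normal coordinates $y$ on disjoint balls $\{|y|<4\delta\}$ around them, positively oriented at $q_1$ and negatively oriented at $q_2$.

The Hopf bundles over the two punctured balls have opposite degrees. They therefore extend, with their connections, to a principal circle bundle over $B\setminus\{q_1,q_2\}$ with a connection $\eta$. Adding two fixed points, the *nuts*, we get a closed manifold $M$ with a smooth map to $B$. We omit pullbacks by this map.

At time $t$, the coordinates $x=2\sqrt t\,y$ identify the part of $M$ over each ball with $\{r<8\delta\sqrt t\}\subset N$. We extend $\rho$ by the constant $1+16\delta\sqrt t$. With $\chi_\circ:=\chi(|y|/\delta)$, we define on $M$
$$V:=1+\frac{\chi_\circ}{2r},\qquad\tilde{\mathbf o}_i:=\chi_\circ\mathbf o_i.$$
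There are three tensors $\tilde{\mathbf o}_i$ at each nut, and $c\cdot\tilde{\mathbf o}$ denotes their linear combination with coefficients $c\in\mathbb R^6$.

### 3.2. The flow on the base

On pairs made of a symmetric 2-tensor and a function on $(B,g_H)$, let
$$\mathcal A(k,f):=(\Delta_Lk-4k,\ \Delta f).$$
The first component is $\Delta-4$ on pure traces and $\Delta+2$ on traceless tensors. For the latter, Koiso's identity [Koi] reads
$$\int|\nabla k|^2=\int\tfrac12|\nabla_ik_{jl}-\nabla_jk_{il}|^2+|\operatorname{div}k|^2+3|k|^2.$$
Hence $\mathcal A\leq-1$ on the first component. Let $\mathbf E$ be the finite-dimensional sum of the eigenspaces of $\mathcal A$ with eigenvalue greater than $-2$, and let $\Pi_0$ be the $L^2$-projection onto it.

**Definition 3.1.** *Controls* on $[T,T']$ are continuous functions $w$ and $\kappa=(\kappa_1,\kappa_2)$ with values in $\mathbb R^6$ and $\mathbf E$. They are *admissible* if $|w|\leq t^{-11/20}$ and $|\kappa|\leq t^{-1/3}$.

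The unknowns on the base are a metric $b$, a function $u$ and two points $p_1,p_2$, close to $g_H$, $0$ and $q_1,q_2$. Put $k=e^{-2u}b$. In each ball, let $\Gamma$ be the Christoffel symbols of $k$ at $p=p_j$ and let $L=k(p)^{-1/2}$. Define a diffeomorphism of $B$, equal to the identity outside the balls, by
$$\psi(y)=y+\chi_\circ(y)\big(p+Ly-\tfrac12\Gamma(Ly,Ly)-y\big).$$
Set $u'=u\circ\psi$ and $k'=\psi^*k$, so that $k'=|dy|^2+O(|y|^2)$ at both $q_j$.

With $\tau=\frac14\log t$ and $W=W(b,g_H)$, we solve
$$\begin{aligned}\partial_\tau b&=-2\operatorname{Ric}(b)-4b+\mathcal L_Wb+2\,du\otimes du+2(\psi^{-1})^*\kappa_1,\\ \partial_\tau u&=\Delta_bu+W(u)+e^{-2u}(\psi^{-1})^*\kappa_2,\end{aligned}\tag{3.1}$$
starting from $(b,u,p_j)=(g_H,T^{-\mu}\varphi,q_j)$ at $t=T$. To specify the motion of the $p_j$, let
$$Y:=(d\psi)^{-1}\Big(\partial_t\psi+\tfrac1{4t}(W-\nabla^bu)\circ\psi\Big).$$
At each nut put $u_0=u'(0)$, $a_i=\partial_{x_i}u'(0)$ and $v_i=dx_i(Y)(0)$. We require
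$$4a+2e^{2u_0}v=-w.\tag{3.2}$$
This is an ordinary differential equation for $p$, because $v=2\sqrt t\,L^{-1}\big(\dot p+\frac1{4t}(W-\nabla^bu)(p)\big)$.

The Ricci tensor of $4tb+e^{2u}d\theta^2$ is
$$\operatorname{Ric}(b)-\nabla^2u-du\otimes du-\tfrac{e^{2u}}{4t}\big(\Delta_bu+|du|_b^2\big)d\theta^2.$$
So (3.1) says exactly that the pullback $\hat g:=e^{2u'}(4tk'+d\theta^2)$ of this metric by $\psi$ satisfies
$$\mathcal E(\hat g,Y)=\tfrac1{2t}\big(4t\kappa_1+\kappa_2\,d\theta^2\big).\tag{3.3}$$

**Lemma 3.2.** *For $T$ large and admissible controls on $[T,T']$, the solution of (3.1)–(3.2) exists on $[T,T']$. If $\bar u$ is the $g_H$-mean of $u$, then, in $C^{20}(g_H)$,*
$$\|b-g_H\|+\|u-\bar u-t^{-\mu}\varphi\|\leq CT^{-\mu/2}t^{-\mu},\qquad|\bar u|+\|\psi-\operatorname{Id}\|\leq CT^{-\mu},$$
$$\|Y\|+\|\partial_tk'\|+\|\partial_tu'\|\leq Ct^{-1-\mu}.$$
*In particular, at both nuts,*
$$C^{-1}t^{-\frac12-\mu}\leq|a|\leq Ct^{-\frac12-\mu}.\tag{3.4}$$

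*Proof.* Let $U=(b-g_H,u-\bar u)$. On pairs whose function has zero mean, $\mathcal A\leq-4\mu$, and $\|U\|_s:=\|(-\mathcal A)^{s/2}U\|_{L^2}$ is an $H^s$ norm. Take $s=30$. We work as long as $\|U\|_s$, $|\bar u|$ and $|p_j-q_j|$ stay below a small constant. Then $\partial_\tau U=\mathcal AU+\mathcal Q(U)+F$, where
$$\|\mathcal Q(U)\|_{s-1}\leq C\|U\|_s\|U\|_{s+1},\qquad\|\mathcal Q(U)\|_{s-2}\leq C\|U\|_s^2,\qquad\|F\|_s\leq Ct^{-1/3}.$$
Therefore
$$\tfrac12\partial_\tau\|U\|_s^2\leq-\tfrac34\|U\|^2_{s+1}+\|F\|_s\|U\|_s\leq-3\mu\|U\|_s^2+Ct^{-1/3}\|U\|_s,$$
which gives $\|U\|_s\leq Ct^{-3\mu/4}$.

Now $U-t^{-\mu}(0,\varphi)$ vanishes at time $T$ and solves the linear equation with a source of size $Ct^{-3\mu/2}$ in $H^{s-2}$. By Duhamel's formula, its norm is at most $CT^{-\mu/2}t^{-\mu}$. Moreover $|\partial_\tau\bar u|\leq Ct^{-3\mu/2}$, and (3.2) gives $|\dot p_j|\leq Ct^{-1-\mu}$ since $\mu<1/20$. Hence $|\bar u|+|p_j-q_j|\leq CT^{-\mu}$, and the smallness assumption persists.

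The bounds on $\psi$, $Y$ and the time derivatives follow from their definitions. Finally,
$$|a|=\frac{|du|_k(p_j)}{2\sqrt t}=\tfrac12t^{-\frac12-\mu}\big(|d\varphi|(q_j)+O(T^{-\mu/2})\big).\qquad∎$$

### 3.3. The approximate metric

Denoting $\eta$-horizontal lifts by "hor", we define
$$\tilde g:=e^{2u'}\big(4tk'+(V-1)|dx|^2+V^{-1}\eta^2\big),\qquad X:=V^{-1}Y^{\rm hor},\qquad\mathcal I\kappa:=4t\kappa_1+\kappa_2V^{-2}\eta^2.$$
These are smooth on $M$. Indeed, for $|y|\leq\delta$,
$$\tilde g=e^{2u'}\big(g_N+4tk'-|dx|^2\big),\qquad X=\sum_i dx_i(Y)\,\nabla^{g_N}x_i,\qquad V^{-1}\eta=K^\flat.$$
Norms on $M$ refer to $\tilde g$. We write $S=\mathcal O(m)$ if $\rho^l|\nabla^lS|\leq Cm$ for $l\leq10$.

Near the nuts we usually take time derivatives at fixed $x$. This replaces $X$ by $X-D$, where $D=\frac1{2t}(x\cdot\partial_x)^{\rm hor}$ is smooth on $N$.

We shall use the following *natural charts*.

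- For $r\leq1$, we take a fixed chart of $N$.
- Around a point with $r\geq1$ and $|y|\leq\delta$, we take the $x$-ball of radius $r/2$. On it we write $\eta=d\theta+\alpha$ with $|\partial^l\alpha|\leq C_l\rho^{-1-l}$.
- Elsewhere, we take finitely many fixed charts of $B$ and trivializations.

In the last two cases we let $\theta$ range over $\mathbb R$. After dividing lengths by $\rho$ and times by $\rho^2$, the metric $\tilde g$ is uniformly equivalent to the Euclidean one in these charts. Moreover $\tilde g$, $\partial_t\tilde g$ and the drift are bounded together with their spatial derivatives.

**Proposition 3.3.** *For admissible controls,*
$$\mathcal E(\tilde g,X)=w\cdot\tilde{\mathbf o}+\tfrac1{2t}\mathcal I\kappa+\mathcal O(t^{-1}\rho^{-1}),\qquad\operatorname{Ric}(\tilde g)=-2a\cdot\tilde{\mathbf o}+\mathcal O(t^{-1}).$$

*Proof.* Outside $\{|y|\leq\delta\}$, the weight $\rho$ is comparable to $\sqrt t$. In natural charts, $\tilde g-\hat g=\mathcal O(t^{-1/2})$, $\partial_t(\tilde g-\hat g)=\mathcal O(t^{-3/2})$ and $X-Y=\mathcal O(t^{-1})$. As $\tilde{\mathbf o}=\mathcal O(t^{-1})$ there, both claims follow from (3.3) and Lemma 3.2.

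On $\{|y|\leq\delta\}$, fix $t$ and take time derivatives at fixed $x$. Consider the five fields on $\mathbb R^3$
$$\beta=(\hat u,\hat k,\hat Y,\dot u,\dot k):=\Big(u'-u_0,\ \ 4tk'-|dx|^2,\ \ Y-\tfrac1{2t}x\cdot\partial_x,\ \ \partial_tu',\ \ \partial_t(4tk')\Big).$$
We measure them at scale $\rho$, multiplying $\hat Y$ by $\rho$ and the last two by $\rho^2$. By Lemma 3.2 and the choice of $\psi$,
$$\beta=\beta_1+\mathcal O(\rho^2/t),\qquad\beta_1:=(a\cdot x,0,v,0,0)=\mathcal O(\rho/\sqrt t).$$

In a natural chart with $r\geq1$, and for $s\in[0,1]$, let $V_s=1+\frac s{2r}$ and $g_s=V_s|dx|^2+V_s^{-1}(d\theta+s\alpha)^2$. These metrics are Ricci-flat, and the $x_i$ are harmonic for them. Regarding the five fields as independent, define
$$\mathcal F_s(\beta):=2\dot u\,G+e^{2u_0+2\hat u}\dot k+2\operatorname{Ric}(G)-\mathcal L_{\hat Y\cdot\nabla^{g_s}x}\,G,\qquad G:=e^{2u_0+2\hat u}(g_s+\hat k).$$
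Then $\mathcal F_0(\beta)=\mathcal E(\hat g,Y)$. Since $X-D-\hat Y\cdot\nabla^{g_N}x=-\rho^{-1}D=\mathcal O(t^{-1})$, we also have $\mathcal F_1(\beta)=\mathcal E(\tilde g,X)+\mathcal O(t^{-1}\rho^{-1})$. Moreover $\mathcal F_s(0)=0$, and the computation (2.3) together with (3.2) gives
$$d_0\mathcal F_s(\beta_1)=-(4a+2e^{2u_0}v)\cdot\nabla^{g_s,2}x=w\cdot\nabla^{g_s,2}x.$$
This equals $w\cdot\mathbf o$ for $s=1$ and vanishes for $s=0$.

After rescaling by $\rho$, the expression $\mathcal F_s(\beta)$ is a smooth function of the 2-jets of $\beta$ and of $(V_s-1,s\alpha)$. The $s$-derivative of the latter pair is $\mathcal O(\rho^{-1})$. By Taylor's formula, the remainder $\mathcal F_s(\beta)-d_0\mathcal F_s(\beta_1)$ is therefore $\mathcal O(t^{-1})$, and its $s$-derivative is $\mathcal O(t^{-1}\rho^{-1})$. Integrating in $s$,
$$\mathcal E(\tilde g,X)=w\cdot\mathbf o+\mathcal E(\hat g,Y)+\mathcal O(t^{-1}\rho^{-1}).$$
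The first claim follows from (3.3), as $V^{-2}\eta^2-d\theta^2=\mathcal O(\rho^{-1})$.

For $r\leq1$, Taylor's formula for $\mathcal F_1$ on $N$ directly gives $\mathcal E(\tilde g,X)=w\cdot\mathbf o+\mathcal O(t^{-1})$. Applied to the term $\operatorname{Ric}(G)$ alone, it gives the second claim on all of $\{|y|\leq\delta\}$. ∎

## 4. Projections on the kernel and on the slow modes

The linearized operator is $P:=\partial_t-\Delta_{L,\tilde g}-\mathcal L_X$. Over the two balls, in the coordinates $x$, the bounds on $\beta$ show that
$$P=\partial_t-e^{-2u_0}\Delta_{L,g_N}+\sum_{l=0}^2\mathcal O(t^{-1/2}\rho^{l-1})*\nabla^l.\tag{4.1}$$
In particular,
$$|P\tilde{\mathbf o}_i|\leq Ct^{-1/2}\rho^{-3}\leq C\rho^{-4}.\tag{4.2}$$

Let $S$ be a symmetric 2-tensor on $M$ at time $t$, and let $1\leq R\leq\delta\sqrt t$. We define $\Theta_RS\in\mathbb R^6$ by its components at each nut, computed with $g_N$:
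$$(\Theta_RS)_i:=\frac{\int_N\chi(r/R)\langle S,\mathbf o_i\rangle}{\int_N\chi(r/R)|\mathbf o_i|^2}.$$
By Lemma 2.1, $\langle\mathbf o_i,\mathbf o_l\rangle=4\rho^{-4}\delta_{il}$. Since $N$ has cubic volume growth,
$$\Theta_R(c\cdot\tilde{\mathbf o})=c,\qquad|\Theta_RS|\leq CR\sup|S|,\qquad|\Theta_RS|\leq C\sup_{r\leq2R}\rho^2|S|.\tag{4.3}$$

We also set $\mathbf m(S):=t^{-3/2}\int_M|S|$, and we define $\Pi S\in\mathbf E$ by
$$\langle\Pi S,e\rangle_{L^2(g_H)}=\frac1{2\pi(4t)^{3/2}}\int_M\langle S,\mathcal Ie\rangle\quad\text{for all }e\in\mathbf E.$$
Thus $|\Pi S|\leq C\mathbf m(S)\leq C\sup|S|$.

**Lemma 4.1.** *Suppose that $PS=f+\nu(t)\cdot\tilde{\mathbf o}$ and $|S|\leq A\rho^{-\sigma}$. Then, for fixed $R$,*
$$\Big|\frac d{dt}\Theta_RS-\nu-\Theta_Rf\Big|\leq\frac{CA}R.$$

*Proof.* Apply $\Theta_R$ to the equation, use (4.1), and move all spatial derivatives onto $\chi(r/R)\mathbf o_i$. The tensor $\Delta_{L,g_N}(\chi(r/R)\mathbf o_i)$ is $O(R^{-4})$ and is supported in $\{R\leq r\leq2R\}$, so it contributes at most $CA/R$. The other terms contribute at most $CAt^{-1/2}\int_N\rho^{-3-\sigma}\leq CA/R$. ∎

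## 5. Liouville theorems

### 5.1. On the Taub–NUT space

**Proposition 5.1.** *Let $S$ solve $\partial_tS=\Delta_LS+\nu(t)\cdot\mathbf o$ weakly on $N\times(-\infty,0]$, with $\nu$ bounded. If $|S|\leq C\rho^{-\sigma}$ and $\Theta_1S=0$, then $S=0$.*

*Proof.* On unit time intervals, $S-(\int\nu)\cdot\mathbf o$ solves the homogeneous equation. Interior estimates show that $S$ is smooth in space and that $|\nabla S|\leq C\rho^{-\sigma}$.

Decompose $S$ as in (2.2). Since $d^*\Omega=0$, the function $f$ and the 1-forms $d^*\phi_i$ solve homogeneous heat equations. As $g_N$ is Ricci-flat, $|f|$ and $|d^*\phi_i|$ are ancient subsolutions of the scalar heat equation, bounded by $C\rho^{-\sigma}$. By the maximum principle, they are at most $Ce^{s\Delta}\rho^{-\sigma}$ for every $s>0$. This tends to $0$ as $s\to\infty$, because $\rho^{-\sigma}$ vanishes at infinity and the heat kernel tends to $0$ by the Li–Yau bound [LY].

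Hence $f=0$ and the $\phi_i$ are closed. By Lemma 2.2, $S=c(t)\cdot\mathbf o$, and $c=\Theta_1S=0$. ∎

### 5.2. On the neck

**Proposition 5.2.** *A solution of the heat equation on $(\mathbb R^3\setminus\{0\})\times(-\infty,0]$ which is bounded by $C|x|^{-\sigma}$ vanishes.*

*Proof.* Cutting off a test function at distance $\varepsilon$ from the origin creates an error $O(\varepsilon^{1-\sigma})$. So the solution is a distributional solution on $\mathbb R^3$, hence smooth and bounded. Its absolute value is at most $Ce^{s\Delta}|x|^{-\sigma}\leq Cs^{-\sigma/2}$ for every $s>0$. ∎

### 5.3. On the hyperbolic base

**Proposition 5.3.** *Let $\gamma<1/2$. Let a pair $U$ and a 1-form $\xi$ solve*
$$\partial_sU=(\mathcal A-2\Pi_0)U,\qquad\partial_s\xi=-(\Delta_H+2)\xi\tag{5.1}$$
*on $(B\setminus\{q_1,q_2\})\times(-\infty,0]$. If $|U|+|\xi|\leq Ce^{-4\gamma s}\operatorname{dist}(\cdot,\{q_1,q_2\})^{-\sigma}$, then $U$ and $\xi$ vanish.*

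*Proof.* The singularities are removable as above. Both operators are at most $-2$. Thus the $L^2$ norm at time $s$ is at most $Ce^{-2(s-s')}e^{-4\gamma s'}$ for all $s'<s$. Let $s'\to-\infty$. ∎

## 6. Linear theory

For $\gamma\in(0,1)$, we use the weight $\varpi:=t^{-\gamma}(\sqrt t/\rho)^\sigma$. Tensors are smooth in space and $C^1$ in time, and suprema are taken over $M\times[T,T']$.

**Proposition 6.1.** *Given $\gamma$, there are $C$ and $T_0$ with the following property. Let $T\geq T_0$, let the controls be admissible, and suppose that*
$$PS=f+\nu(t)\cdot\tilde{\mathbf o},\qquad\Theta_1S=0,\qquad S(T)=0.$$

1. *We have $\sup|S|/\varpi\leq C\sup t^\gamma\big(\rho^2|f|+\mathbf m(S)\big)$.*
2. *If $\gamma<1/2$ and $f=f_0-\frac1{2t}\mathcal I\Pi S$, then $\sup|S|/\varpi\leq C\sup t^\gamma\rho^2|f_0|$.*

*Proof.* Both parts are proved by contradiction, along sequences with $T_n\to\infty$. By Lemma 3.2, we then have $u'\to0$, $k'\to g_H$ and $tY\to0$, uniformly in time.

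Limits are extracted with local parabolic $W^{2,1}_p$ estimates in natural charts, for $p$ large. These give Hölder bounds up to the initial time. If the rescaled initial time stays finite, the limit vanishes there and we extend it by zero to the past.

*Compactness away from the nuts.* Suppose that $|S_n|\leq C\varpi$. Suppose also that $f_n$ equals $f_{0,n}$ or $f_{0,n}-\frac1{2t}\mathcal I\Pi S_n$, where $t^\gamma\rho^2|f_{0,n}|\leq\varepsilon_n\to0$. Take times $t_n$ and scales $\rho_n\to\infty$ with $\rho_n\leq C\sqrt{t_n}$, and let $\varpi_n$ be the corresponding value of $\varpi$. Consider a region where $\rho$ is comparable to $\rho_n$, $t$ is comparable to $t_n$, and $0\leq t_n-t\leq C\rho_n^2$.

The term $\nu_n\cdot\tilde{\mathbf o}$ need not be negligible there, but its time integral is. Indeed, let $\mathcal N_n(t)=\int_{t_n}^t\nu_n$. Integrate Lemma 4.1 with $R$ a small multiple of $\rho_n$ and $A=C\varpi_n\rho_n^\sigma$. By (4.3), and since $t_n^{-\gamma}\leq C\varpi_n$,
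$$|\mathcal N_n|\leq C\varpi_n\rho_n^{1+\sigma}+C\rho_n^2\big(\varepsilon_n+t_n^{-1/2}\big)t_n^{-\gamma}=o(\varpi_n\rho_n^2).$$
So $\mathcal N_n\cdot\tilde{\mathbf o}=o(\varpi_n)$, together with its rescaled spatial derivatives. By (4.2),
$$P(S_n-\mathcal N_n\cdot\tilde{\mathbf o})=f_n+o(\varpi_n\rho_n^{-2}).$$
After parabolic rescaling by $\rho_n$, a subsequence of $S_n/\varpi_n$ thus converges locally uniformly, and $\nu_n$ does not appear in the limit equation. The period of $\theta$ tends to $0$, so the limit is independent of $\theta$. Changes of trivialization tend to the identity, so the local limits agree on overlaps.

*Proof of (1).* If it fails, we find $S_n$ with $|S_n|\leq\varpi$, equality at some $(z_n,t_n)$, and $\sup t^\gamma(\rho^2|f_n|+\mathbf m(S_n))\to0$. Let $\rho_n=\rho(z_n,t_n)$. After passing to a subsequence, there are three cases.

- *$\rho_n$ is bounded.* Lemma 4.1 with $R=1$ gives $|\nu_n|\leq C\varpi_n$ on bounded intervals ending at $t_n$. By (4.1), $S_n/\varpi_n$ converges to a nonzero tensor on $N\times(-\infty,0]$. This contradicts Proposition 5.1.
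- *$\rho_n\to\infty$ and $\rho_n/\sqrt{t_n}\to0$.* The rescaled limit is nonzero. Its components solve the heat equation on $\mathbb R^3\setminus\{0\}$ and are bounded by $C|x|^{-\sigma}$. This contradicts Proposition 5.2.
- *$\rho_n$ is comparable to $\sqrt{t_n}$.* By equicontinuity, $|S_n(t_n)|\geq C^{-1}t_n^{-\gamma}$ on a set of volume at least $C^{-1}t_n^{3/2}$. This contradicts $t_n^\gamma\mathbf m(S_n)\to0$.

*Proof of (2).* Since $\rho^2t^{-1}|\mathcal I\Pi S|\leq C\mathbf m(S)$, part (1) reduces us to bounding $\sup t^\gamma\mathbf m(S)$. If this fails, we find $S_n$ with $t^\gamma\mathbf m(S_n)\leq1$, equality at some $t_n$, and $\sup t^\gamma\rho^2|f_{0,n}|\to0$. By (1), $|S_n|\leq C\varpi$. Away from the nuts, write
$$t_n^\gamma S_n=4t\,k_n+2\sqrt t\,(\xi_n\otimes\eta+\eta\otimes\xi_n)+\phi_n\eta^2,$$
with $k_n$ and $\xi_n$ horizontal, and use the time $s=\frac14\log(t/t_n)$.

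By the compactness above, $(k_n,\phi_n)$ and $\xi_n$ subconverge to fields $U$ and $\xi$ on $(B\setminus\{q_1,q_2\})\times(-\infty,0]$. These obey the bound of Proposition 5.3. Both $\Pi$ and $\mathbf m$ pass to the limit by dominated convergence, so the limit is nonzero.

For the product metric $4tg_H+d\theta^2$, the operator $4t\Delta_L$ acts on the three components as $\Delta_{L,g_H}$, $-\Delta_H$ and $\Delta$. The factors $4t$ and $2\sqrt t$ produce the additional terms $-4k$ and $-2\xi$. The limit equation is therefore (5.1), which contradicts Proposition 5.3. ∎

## 7. Non-linear analysis

### 7.1. Set-up

The metric $\tilde g(T)$ does not depend on the controls. Let $h_T$ be any smooth symmetric 2-tensor with
$$\|h_T\|_{C^{10}(\tilde g(T))}<T^{-10},\tag{7.1}$$
and put $h_0(t)=\chi(t-T)h_T$. We solve
$$\partial_tg=-2\operatorname{Ric}(g)+\mathcal L_{X+W(g,\tilde g)}\,g,\qquad g(T)=\tilde g(T)+h_T.\tag{7.2}$$
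Write
$$h:=g-\tilde g,\qquad c:=\Theta_1(h-h_0),\qquad S:=h-h_0-c\cdot\tilde{\mathbf o}.$$
Then $\Theta_1S=0$, and both $c$ and $S$ vanish at time $T$. We close the system with the feedback laws
$$w=t^{-1/5}c,\qquad\kappa=\Pi S.\tag{7.3}$$

The coupled system can be solved for a short time. Indeed, given continuous controls, we solve (3.1)–(3.2) and then the strictly parabolic equation (7.2). The formulas (7.3) return new controls, which depend continuously on the old ones and are uniformly Lipschitz in time. On a short interval, Schauder's fixed point theorem applies. The same argument extends a solution past any time up to which it stays smooth.

Linearizing (7.2) at $\tilde g$ gives
$$Ph=Q(h)-\mathcal E(\tilde g,X),\qquad|Q(h)|\leq C\big(|h||\nabla^2h|+|\nabla h|^2+\rho^{-2}|h|^2\big).\tag{7.4}$$

### 7.2. Long-time existence

**Proposition 7.1.** *For $T$ large, the coupled system has a solution on $[T,\infty)$ with admissible controls, and*
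$$\rho^l|\nabla^lh|\leq Ct^{-3/8},\qquad0\leq l\leq4.\tag{7.5}$$

*Proof.* Assume that on $[T,T']$ the controls are admissible and $|h|\leq t^{-3/8}$. We improve these bounds by a factor 2.

*Step 1: the controls and the derivatives of $h$.* By (4.3), $|c|+|S|\leq Ct^{-3/8}$. Hence $|w|\leq Ct^{-23/40}$ and $|\kappa|\leq Ct^{-3/8}$, which improves admissibility for $T$ large. By Proposition 3.3, $\rho^2\mathcal E(\tilde g,X)=\mathcal O(t^{-3/8})$.

In a rescaled natural chart, (7.4) is thus a Ricci–DeTurck system with a bounded background and drift. Its solution has size $\epsilon=Ct^{-3/8}\ll1$, and its source and initial data have size $\epsilon$ with their spatial derivatives. The local Bernstein estimates for this system [Sh] give (7.5). They follow from the maximum principle applied to $(C\epsilon^2+|\nabla^{l-1}h|^2)|\nabla^lh|^2$, and require no time regularity of the drift or the source.

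*Step 2: the tensor $S$.* By (7.3), (7.4) and Proposition 3.3,
$$PS=f_0-\tfrac1{2t}\mathcal I\Pi S-(\dot c+w)\cdot\tilde{\mathbf o},\qquad f_0=Q(h)-Ph_0-c\cdot P\tilde{\mathbf o}+\mathcal O(t^{-1}\rho^{-1}).$$
Using (4.2), (7.1) and (7.5), we find
$$|f_0|\leq C\big(t^{-3/4}\rho^{-2}+t^{-1}\rho^{-1}\big)\leq Ct^{-1/2}\rho^{-2}.\tag{7.6}$$
Proposition 6.1(2) with $\gamma=0.49$ gives
$$|S|\leq Ct^{-0.48}\rho^{-\sigma}.\tag{7.7}$$

*Step 3: the coefficient $c$.* Fix $t_*\leq T'$ and $R=t_*^{1/10}$, and work on $[t_0,t_*]$ with $t_0=\max(T,t_*/2)$. By (4.3), (7.6) and (7.7),
$$|\Theta_RS|\leq Ct^{-0.38},\qquad\big|\Theta_R\big(f_0-\tfrac1{2t}\mathcal I\Pi S\big)\big|\leq Ct^{-3/4}.$$
Lemma 4.1 then shows that $Z:=c+\Theta_RS$ satisfies $|\dot Z+w|\leq Ct^{-0.58}$. By (7.3),
$$|\dot Z+t^{-1/5}Z|\leq Ct^{-0.58}.$$
Consequently,
$$|Z(t_*)|\leq|Z(t_0)|\,e^{-(t_*-t_0)t_*^{-1/5}}+Ct_*^{-0.38}.$$
The first term vanishes if $t_0=T$, and is at most $Ce^{-t_*^{4/5}/2}$ otherwise. Thus $|c|\leq Ct^{-0.38}$.

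*Conclusion.* We have obtained $|h|\leq Ct^{-0.38}\leq\frac12t^{-3/8}$ for $T$ large. Take a solution which is maximal among those satisfying the assumed bounds. If its interval were bounded, (7.5) and interior regularity would extend it smoothly to the endpoint. By the improved bounds, it would then extend further with the assumed bounds still valid. So it is defined on $[T,\infty)$. ∎

Pulling $g(t)$ back by the flow of $-X-W(g,\tilde g)$, we obtain the Ricci flow starting at $\tilde g(T)+h_T$. It is therefore immortal for every initial metric in the open set (7.1).

## 8. Curvature estimates

We fix $T$ large enough for Proposition 7.1 and for Proposition 6.1 with $\gamma=3/4$. From now on, constants may depend on the solution.

### 8.1. The Ricci curvature

Proposition 3.3 and (7.5) give
$$\rho^l|\nabla^l\operatorname{Ric}(g)|\leq C\big(t^{-1}+t^{-3/8}\rho^{-2}\big),\qquad0\leq l\leq2.\tag{8.1}$$
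This is too weak to detect the term $-2a\cdot\tilde{\mathbf o}$. We improve it by applying the linear theory to the Ricci tensor itself.

**Proposition 8.1.** *For large $t$,*
$$|\operatorname{Ric}(g)+2a\cdot\tilde{\mathbf o}|\leq Ct^{-11/20},\qquad|\operatorname{Ric}(g)|\leq C\big(t^{-1}+t^{-1/2}\rho^{-5/4}\big).$$

*Proof.* Along (7.2), $\partial_t\operatorname{Ric}(g)=\Delta_{L,g}\operatorname{Ric}(g)+\mathcal L_{X+W(g,\tilde g)}\operatorname{Ric}(g)$. By (7.5) and (8.1), it follows that $|P\operatorname{Ric}(g)|\leq Ct^{-3/4}\rho^{-2}$.

Write $\operatorname{Ric}(g)=S'+e\cdot\tilde{\mathbf o}$ with $e=\Theta_1\operatorname{Ric}(g)=O(t^{-3/8})$. Then $\Theta_1S'=0$. By (4.2) and (8.1),
$$|PS'+\dot e\cdot\tilde{\mathbf o}|\leq Ct^{-3/4}\rho^{-2},\qquad\mathbf m(S')\leq Ct^{-1}.$$
Apply Proposition 6.1(1) with $\gamma=3/4$ to $(1-\chi(t-T))S'$. We get
$$|S'|\leq Ct^{-0.74}.\tag{8.2}$$

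To identify $e$, take $R=t^{0.18}$. By (4.3) and (8.2),
$$\Theta_R\operatorname{Ric}(g)=e+O(t^{-0.56}).$$
On the other hand, Proposition 3.3 and (7.5) give, for $r\leq2R$,
$$\operatorname{Ric}(g)=-2a\cdot\mathbf o+e^{-2u_0}d_{g_N}\!\operatorname{Ric}(h)+O\big(t^{-1}+t^{-7/8}\rho^{-1}+t^{-3/4}\rho^{-2}\big).$$
By (4.3), the error term contributes $O(t^{-0.64})$ to $\Theta_R$.

By Lemma 2.1, the formal adjoint of $d_{g_N}\!\operatorname{Ric}$ annihilates $\mathbf o_i$. It therefore maps $\chi(r/R)\mathbf o_i$ to a tensor of size $O(R^{-4})$ supported in $\{R\leq r\leq2R\}$. Hence
$$\big|\Theta_R\big(d_{g_N}\!\operatorname{Ric}(h)\big)\big|\leq Ct^{-3/8}R^{-1}=Ct^{-0.555}.$$
Thus $e=-2a+O(t^{-11/20})$, and the first claim follows from (8.2).

In particular $|e|\leq Ct^{-1/2}$. By (8.1) and (8.2),
$$|S'|\leq Ct^{-1}+C\min\big(t^{-0.74},\,t^{-3/8}\rho^{-2}\big).$$
The minimum is at most $(t^{-0.74})^{3/8}(t^{-3/8}\rho^{-2})^{5/8}\leq t^{-1/2}\rho^{-5/4}$. This proves the second claim. ∎

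### 8.2. The scalar curvature

**Proposition 8.2.** *We have $|\operatorname{Scal}(g)|\leq C/t$.*

*Proof.* The lower bound holds along any Ricci flow on a closed manifold. For each $\varepsilon>0$, the upper bound holds on $\{\rho\geq\varepsilon\sqrt t\}$ by (8.1).

On $\{\rho\leq\varepsilon\sqrt t\}$, let $\Box=\partial_t-\Delta_g-X-W(g,\tilde g)$. By Proposition 8.1,
$$\Box\operatorname{Scal}=2|\operatorname{Ric}|^2\leq C\big(t^{-2}+t^{-1}\rho^{-5/2}\big).$$
In the coordinates $x$, the operator $\Box$ differs from $\partial_t-e^{-2u_0}\Delta_{g_N}$ by terms in $\nabla^2$ and $\rho^{-1}\nabla$ whose coefficients are $O(\varepsilon+t^{-3/8})$. Consider
$$\Phi:=t^{-1}\big(1+\rho^{-1/2}-t^{-1/4}\rho^{1/2}\big).$$
By (2.1),
$$-\Delta_{g_N}\Phi\geq t^{-1}\rho^{-5/2}+t^{-5/4}\rho^{-3/2}.$$
The right side controls $|\nabla^2\Phi|+\rho^{-1}|\nabla\Phi|$. It is also at least $\varepsilon^{-3/2}t^{-2}$, while $|\partial_t\Phi|\leq Ct^{-2}$. So for $\varepsilon$ small and $t$ large,
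$$\Box\Phi\geq C^{-1}\big(t^{-2}+t^{-1}\rho^{-5/2}\big),\qquad\frac1{2t}\leq\Phi\leq\frac2t.$$
The maximum principle gives $\operatorname{Scal}\leq C\Phi$ on this region. ∎

### 8.3. Proof of Theorem 1.2

Take the open set (7.1). The statements are unaffected by diffeomorphisms and by the translation of time by $T$, so it suffices to check them for $g(t)$.

By (7.5) and the form of $\tilde g$, the curvature of $g$ is bounded. Near the nuts it approaches that of $e^{2u_0}g_N$, which is not flat. Together with Proposition 8.2, this proves (1).

By Proposition 8.1 and Lemma 2.1, we have $|\operatorname{Ric}(g)|\leq C(|a|+t^{-11/20})$. At a nut, the eigenvalues of $\operatorname{Ric}(g)$ are
$$\pm2e^{-2u_0}|a|+O(t^{-11/20}).$$
Since $\frac12+\mu<\frac{11}{20}$, (2) follows from (3.4).

Finally, $g$ and $\tilde g$ are bi-Lipschitz with a constant tending to $1$. The orbits have bounded length for $\tilde g$, and their length is bounded below away from the nuts. The quotient metric of $\tilde g/4t$ is
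$$\psi^*b+\frac{e^{2u'}\chi_\circ}{4\sqrt t\,|y|}\,|dy|^2.$$
The second term changes distances by $o(1)$, and $b\to g_H$ by Lemma 3.2. This proves (3). ∎
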